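\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\U}{\mathrm U}
\newcommand{\M}{\mathbf M}
\newcommand{\bt}{\mathbf t}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ch}{\operatorname{ch}}
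\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Characters at the critical level]{Irreducible characters of affine Lie superalgebras at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the characters of all irreducible highest weight modules of critical level over the untwisted affine Lie algebras and the untwisted affine Lie superalgebras of types $\Sl(m|n)$ $(m\ne n)$, $\osp(m|2n)$, $D(2,1;a)$, $F(4)$ and $G(3)$.
\end{abstract}

\maketitle

\section{Introduction}

At the critical level, Verma modules over an affine Lie superalgebra acquire singular vectors along the imaginary roots, and neither the Weyl--Kac formula nor the usual Kazhdan--Lusztig theory applies. The problem of finding the irreducible characters at this level goes back to Kac and Kazhdan \cite{KK}. For affine Lie algebras the answer is known for generic weights (see \cite{FF}), for weights with dominant integral finite part \cite{FG}, and for subgeneric weights \cite{AF}. For regular weights it is the subject of the Feigin--Frenkel conjecture (see \cite{AF}), of which we understand that Dhillon and Yang have announced a proof.

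Much less is known when there are isotropic roots. The Kazhdan--Lusztig theories of \cite{CLW,BW} concern finite dimensional superalgebras, and the character formula conjectured by Kac and Wakimoto \cite[\S9]{KW} and studied in \cite{GK} excludes the critical level. The only general result at this level that we know of is Gorelik's formula for generic weights \cite{Go}.

We solve the problem for all critical weights, including singular, atypical and non-integral ones, for the untwisted affinisations of the simple Lie algebras and of
\begin{equation}\label{eq:list}
\Sl(m|n)\ (m\neq n),\qquad \osp(m|2n),\qquad D(2,1;a),\qquad F(4),\qquad G(3).
\end{equation}
Theorem \ref{thm:main} gives a finite recursion of Kazhdan--Lusztig type for the multiplicities in the Jantzen filtrations of Verma modules. The recursion is governed by an explicit ordered product over the positive roots (Definition \ref{def:Psi}), in which the imaginary root $n\delta$ enters through the elementary divisors of a product of rank one perturbations of the identity. Corollary \ref{cor:twisted} carries the result over to a lattice of weights for one twisted series. Type $A(n,n)$ and the remaining twisted cases are not treated.

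The proof starts from the idea behind the {\em quantum correspondences} of Xu and Zhang \cite{XZ1,XZ2}: after a smash product with a group of signs, super relations become ordinary ones, and theorems about the ordinary object can be transferred. The correspondences used in \cite{XZ1} change the parity of non-isotropic roots only. We first polarise the generators, after which the same substitution removes the parity of every root. The Shapovalov form then becomes a map between cohomology groups of a rank one local system, as in the work of Schechtman and Varchenko \cite{SV}. The theorem that we transfer is Gabber's theorem on weights \cite{BB}. It yields a wall crossing formula, and each wall is then computed algebraically.

All algebras are defined over $\C$, and modules which differ by a change of parity are identified. A bar denotes the substitution $v\mapsto v^{-1}$.

\section{Irreducible characters at the critical level}\label{sec:statement}

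Let $\dot\g$ be a simple Lie algebra or one of the superalgebras \eqref{eq:list}. Fix a nondegenerate invariant form, a Cartan subalgebra $\dot\h$ of dimension $r$, and any Borel subalgebra containing $\dot\h$. Let $\g=\n^-\oplus\h\oplus\n^+$ be the untwisted affinisation. We write $x(n)$ for the $n$-th mode of $x\in\dot\g$, and identify $\h$ with $\h^*$. The simple roots are $\alpha_0,\dots,\alpha_r$, the Chevalley generators satisfy $[e_i,f_j]=\delta_{ij}\alpha_i$, and $\delta$ is the minimal imaginary root. Let $\rho$ be a Weyl vector, so that $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. Choose $\xi\in\h$ with $(\xi,\alpha_i)=1$ for all $i$, so that $(\xi,\gamma)=\hgt\gamma$.

Denote by $M(\lambda)$ and $L(\lambda)$ the Verma module and the irreducible module with highest weight $\lambda-\rho$. The weight $\lambda$ is {\em critical} if $(\lambda,\delta)=0$. Let $M(\lambda)^k$ be the Jantzen filtration defined by the deformation $\lambda+t\xi$, and put
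\[
p_{\mu\lambda}(v)=\sum_{k\ge0}\,[M(\lambda)^k/M(\lambda)^{k+1}:L(\mu)]\,v^k .
\]
Since the top layer is $L(\lambda)$, we have $p_{\lambda\lambda}=1$, and $p_{\mu\lambda}\in v\Z[v]$ for $\mu\neq\lambda$.

Fix a critical weight $\lambda$ and an integer $N\ge\hgt\delta$. Let $Q_N$ be the set of elements of $\sum_i\Z_{\ge0}\alpha_i$ of height at most $N$, and let $\Xi=\lambda-Q_N$. Our operators act on the free $\Z[v^{\pm1}]$-module with basis $e^\mu$ $(\mu\in\Xi)$, with the convention that $e^\mu=0$ for $\mu\notin\Xi$.

Choose $\eta\in\h$ with $(\eta,\alpha_i)\in\Z$ and $(\eta,\delta)=0$, such that non-proportional elements $\gamma$ of $Q_N$ have different {\em slopes} $(\eta,\gamma)/\hgt\gamma$. This condition excludes only finitely many hyperplanes. Write $\gamma\prec\gamma'$ if $\gamma$ has the smaller slope.

Call a root {\em indivisible} if it is not twice a root, and let $\Delta_N$ be the set of indivisible real roots in $Q_N$. A non-isotropic $\beta\in\Delta_N$ is {\em singular} for $\mu$ if $n_\beta(\mu):=2(\mu,\beta)/(\beta,\beta)$ is a positive integer, which is moreover odd when $\beta$ is odd. An isotropic $\beta$ is singular for $\mu$ if $(\mu,\beta)=0$, and we then put $n_\beta(\mu)=1$. In both cases let $\beta{\downarrow}\mu=\mu-n_\beta(\mu)\beta$.

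\begin{defi}\label{def:real}
For $\beta\in\Delta_N$, put $X_\beta e^\mu=0$ if $\beta$ is not singular for $\mu$. Otherwise put
\[
X_\beta e^\mu=\begin{cases}
e^{\beta\downarrow\mu},&(\beta,\beta)\neq0,\\
\sum_{j\ge1}(-1)^{j-1}e^{\mu-j\beta},&(\beta,\beta)=0,
\end{cases}
\]
and, when $\beta{\downarrow}\mu\in\Xi$, let $c_\beta(\mu)\in\Z$ be the coefficient of $e^{\beta\downarrow\mu}$ in
$\sum_{\beta'\prec\beta''}[X_{\beta'},X_{\beta''}]\,e^\mu$.
Define
\[
T_\beta^\pm e^\mu=\begin{cases}
e^\mu+v^{c_\beta(\mu)\pm1}e^{\beta\downarrow\mu},&\text{if $\beta$ is singular for $\mu$},\\
e^\mu,&\text{otherwise}.
\end{cases}
\]
\end{defi}

By a {\em chamber} we mean a chamber of the arrangement which the roots of $\dot\g$ define in the real dual of their lattice. Choose a gallery from the chamber of $\eta$ to that of $-\eta$ which crosses each wall once. Let $\alpha^{(1)},\dots,\alpha^{(L)}$ be the indivisible roots, positive on $\eta$, which define these walls in the order of crossing. Put $\varepsilon_\alpha=-1$ if $\alpha$ is isotropic, and $\varepsilon_\alpha=1$ otherwise.

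\begin{defi}\label{def:imag}
For $n\ge1$ and $\mu\in\Xi$, define automorphisms of $\dot\h\otimes\C((t))$ by
\begin{equation}\label{eq:R}
R_{n,\alpha}(h)=h-\frac{\varepsilon_\alpha\,n\,(h,\alpha)}{(\mu+t\eta,\alpha)+\frac n2(\alpha,\alpha)}\;\alpha,
\qquad R_n=R_{n,\alpha^{(L)}}\cdots R_{n,\alpha^{(1)}} .
\end{equation}
Let $t^{k_{n,1}(\mu)},\dots,t^{k_{n,r}(\mu)}$, with exponents in $\Z$, be the elementary divisors of $R_n$ over $\C[[t]]$. Define
\[
T_\delta^\pm e^\mu=e^\mu\prod_{n\ge1}\prod_{j=1}^r\left(1-v^{k_{n,j}(\mu)\pm1}e^{-n\delta}\right)^{-1}.
\]
\end{defi}

\begin{defi}\label{def:Psi}
Let
\[
\Psi=\prod_{\beta\in\Delta_N\cup\{\delta\}}(T_\beta^+)^{-1}\,T_\beta^-,
\]
where the slopes increase from left to right. Write $\Psi e^\nu=\sum_\mu\Psi_{\mu\nu}e^\mu$.
\end{defi}

We can now state our main result, which is proved in Section \ref{sec:proof}.

\begin{theo}[Main Theorem]\label{thm:main}
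Let $\lambda$ be any critical weight. For all $\mu<\nu$ in $\Xi$,
\begin{equation}\label{eq:KL}
\overline{p_{\mu\nu}}-p_{\mu\nu}=\sum_{\mu\le\pi<\nu}p_{\mu\pi}\,\Psi_{\pi\nu}.
\end{equation}
Thus $-p_{\mu\nu}$ is the part of positive degree of the right hand side, and the matrix $P=(p_{\mu\nu})$ is determined recursively. In all weights $\lambda-\rho-\gamma$ with $\gamma\in Q_N$,
\[
\ch L(\lambda)=\sum_{\mu\in\Xi}\left(P(1)^{-1}\right)_{\mu\lambda}\ch M(\mu).
\]
\end{theo}

Since $N$ is arbitrary, this determines $\ch L(\lambda)$ completely.

\begin{rem}
Here is a check. Take $\dot\g=\Sl(2|1)$ with $\alpha_1,\alpha_2$ isotropic and $(\alpha_1,\alpha_2)=1$. Let $\lambda=0$, so that $L(\lambda)$ is the simple vacuum module of level $-1$. Let $N=3$, and let $\eta$ take the values $1,-3,2$ on $\alpha_0,\alpha_1,\alpha_2$. Then $R_1$ has elementary divisors $t^{-2},t^2$, and $\Psi_{-\delta,0}=2(v^{-3}-v^{-1})$. The recursion gives
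\[
p_{-\alpha_i,0}=v,\qquad p_{-\alpha_0-\alpha_i,0}=v^2\quad(i=1,2),\qquad p_{-\delta,0}=2v^3 .
\]
The weight space of depth $\delta$ in $L(0)$ comes out with dimension $6-1-1-2=2$. This is correct, as the space is $\dot\h(-1)$.
\end{rem}

\begin{coro}\label{cor:twisted}
Suppose that all $(\alpha_i,\alpha_j)$ are integers. Let $\g'$ be the contragredient superalgebra obtained from $\g$ by changing the parity of each $\alpha_i$ for which $(\alpha_i,\alpha_i)$ is odd. If $\lambda$ is critical and all $(\lambda-\rho,\alpha_i)$ are integers, then Theorem \ref{thm:main} also gives the character of the irreducible $\g'$-module with highest weight $\lambda-\rho$.
\end{coro}

For $\g=\osp(2m+1|2n)^{(1)}$ with the standard form, $\g'$ is its partner $\Sl(2n+1|2m)^{(2)}$ in \cite{XZ2}. The pairs $(\osp(1|2n)^{(1)},A_{2n}^{(2)})$ and $(B_n^{(1)},\Sl(1|2n)^{(2)})$ of \cite{XZ1} are special cases.

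\section{Proof of the main theorem}\label{sec:proof}

Let $A$ be the completed local ring of the plane $\C\xi+\C\eta$ at the origin, $K$ its field of fractions, and $\bt$ the tautological point of the plane over $A$. For $\mu\in\Xi$, let $\M=\M(\mu)=A\otimes\U(\n^-)$ be the Verma module with highest weight $\mu-\rho+\bt$, and let $V=V(\mu)=K\otimes_A\M$. A subscript $\gamma$ denotes the weight space of {\em depth} $\gamma$, that is, $\gamma$ below the highest weight. All assertions about these modules refer to depths in $Q_N$.

Let $\tau$ be the anti-automorphism of the associative algebra $\U(\g)$ which fixes $\h$ and exchanges $e_i$ and $f_i$. It defines the Shapovalov form on $V$. Let $e^j$ and $f^j$ be dual bases of $\n^+$ and $\n^-$, of weights $\pm\beta_j$. The Casimir operator shows that $\sum_jf^je^j$ acts on $V_\gamma$ by
\[
D(\gamma)=(\mu+\bt,\gamma)-\tfrac12(\gamma,\gamma),
\]
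which is nonzero for $\gamma\ne0$. Hence the form is nondegenerate. Let $\M^\vee\supset\M$ be the dual lattice, and let $F_\gamma\in V_\gamma\otimes V_\gamma$ be the inverse of the form. Applying $\sum_jf^je^j$ to the first tensor factor gives the recursion (cf.\ \cite{ABRR})
\begin{equation}\label{eq:F}
F_0=1\otimes1,\qquad D(\gamma)F_\gamma=\sum_j\big(f^j\otimes\tau(e^j)\big)F_{\gamma-\beta_j}.
\end{equation}
These tensor products carry no signs.

\subsection{Smash products}\label{sec:smash}

This subsection and the next are valid for any symmetric matrix $(\alpha_i,\alpha_j)$, any parities and any $\mu$. Fix $\gamma=\sum d_i\alpha_i$ of height $m\geq1$. Colour the labels $a=1,\dots,m$ by indices $i(a)$, using $i$ exactly $d_i$ times. Let $\fS=\prod_iS_{d_i}$ be the group of colour preserving permutations, and let $\chi$ be the product of the sign characters of the $S_{d_i}$ with $\alpha_i$ odd. Put
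\[
u_{ab}=-(\alpha_{i(a)},\alpha_{i(b)}),\qquad u_{a0}=(\mu-\rho+\bt,\alpha_{i(a)}).
\]
On the free module spanned by the orderings $w=(w_1,\dots,w_m)$ of the labels, define the form
\begin{equation}\label{eq:G}
G(w,w')=\prod_{a=1}^m\sum_bu_{ab},
\end{equation}
where $b$ runs over $0$ and the labels to the right of $a$ in both $w$ and $w'$. This form does not involve the parities.

\begin{lem}\label{lem:smash}
The Gram matrix of the words $f_{i_1}\cdots f_{i_m}\in\M_\gamma$ is a nonzero constant times the matrix of $G$ in a basis of the $\chi$-isotypic component.
\end{lem}

\begin{proof}
Consider the superalgebra generated by $\h$ and elements $\tilde e_a,\tilde f_a$ with the weights and parities of $e_{i(a)},f_{i(a)}$, subject to $[\tilde e_a,\tilde f_b]=\delta_{ab}\alpha_{i(a)}$. Form its smash product with the group generated by commuting involutions $\sigma_a$, one for each odd label. Here $\sigma_a$ changes the signs of $\tilde e_a,\tilde f_a$, and fixes the other generators and the highest weight vector. Following \cite[\S3]{XZ1}, put
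\[
e'_a=\Big(\prod_{b>a}\sigma_b\Big)\tilde e_a,\qquad f'_a=\tilde f_a\prod_{b\ge a}\sigma_b
\]
for odd $a$, and $e'_a=\tilde e_a$, $f'_a=\tilde f_a$, $\sigma_a=1$ for even $a$. Then
\[
e'_af'_b-f'_be'_a=\delta_{ab}\,\alpha_{i(a)}\sigma_a .
\]
On a word which does not contain the label $a$, the element $\sigma_a$ acts trivially. So on multilinear words the primed generators obey the rules of an ordinary Lie algebra: $e'_a$ deletes $f'_a$ and multiplies by $\sum_bu_{ab}$, summed over $0$ and the labels to the right of $a$. The Gram matrix of the primed words is therefore $G$.

We have $f'_{w_1}\cdots f'_{w_m}=\varsigma(w)\tilde f_{w_1}\cdots\tilde f_{w_m}$ on the highest weight vector, where $\varsigma(w)$ is $-1$ to the number of pairs of odd labels occurring in increasing order. The same sign appears for the $e'_a$, and $\varsigma(gw)=\chi(g)\varsigma(w)$ for $g\in\fS$. Now substitute $f_i\mapsto\sum_{i(a)=i}\tilde f_a$ in a word and take the multilinear part. This multiplies all pairings by $|\fS|$. It sends the word to $\sum\varsigma(w)\,w$, summed over the orderings with the given sequence of colours, and these sums form a basis of the $\chi$-isotypic component.
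\end{proof}

\subsection{The correspondence with local systems}\label{sec:local}

Put $z_0=0$. Let $\mathcal A$ be the arrangement in $\C^m$ of the hyperplanes $z_a=z_b$ $(0\le b<a\le m)$, and let $H_0$ be the hyperplane $\sum z_a=1$. The function $\sum z_a$ is nonzero on every nonzero flat of $\mathcal A$, so $H_0$ is in general position. Let $U$ be the complement of all these hyperplanes. Write $\ell_H$ for an equation of $H$, and put $\omega_H=d\log\ell_H$.

Give $z_a=z_b$ the exponent $a_H=\kappa u_{ab}$, and $H_0$ the exponent $\epsilon$. Here $\kappa\ne0$ and $\epsilon$ are complex numbers such that $|\kappa|\sum|u_{ab}|<|\epsilon|<\frac12$ at $\bt=0$. Let $E_A$ be the local system of $A$-modules defined by the connection $d+\sum a_H\omega_H$, and let $E$ be its fibre at $\bt=0$. The next lemma is a version for families of results in \cite{SV,BBM}.

\begin{lem}\label{lem:dict}
On the $(\chi\cdot\mathrm{sgn})$-isotypic components, the natural map $H^m_c(U,E_A)\to H^m(U,E_A)$ is a map of free $A$-modules whose matrix is a unit times the Gram matrix of Lemma \ref{lem:smash}. The same holds for $E$ over $\C$. In particular, the image of the map and the saturation of the image are $\M_\gamma\subset\M_\gamma^\vee$.
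\end{lem}

\begin{proof}
We work over a self-injective Artinian quotient of $A$ and pass to the limit. Let $O$ be the algebra generated by the $\omega_H$ with $H\in\mathcal A$, and put $\Theta=\sum_{H\in\mathcal A}a_H\omega_H$. Since the exponents are small, the complex of logarithmic forms computes the cohomology \cite{ESV}. In degrees at most $m$ this complex is $O\oplus\omega_{H_0}O$, with differential $\Theta+\epsilon\omega_{H_0}$. Thus $H^m\cong O^m$, for the local system and for its dual, with $\omega_{H_0}\equiv-\Theta/\epsilon$.

By Poincar\'e duality, the natural map is given by the class of the diagonal in $H^{2m}(U\times U)=O^m\otimes O^m$. Use coordinates $(x,y)$ on $U\times U$, and put
\[
s_a=x_a-y_a,\qquad
\zeta_a=-\sum_Ha_H\,\frac{\partial\ell_H}{\partial z_a}\,\frac{d\ell_H(y)}{\ell_H(x)\ell_H(y)} .
\]
Modulo the forms $ds_a$, each $\zeta_a$ is closed and the connection form is $\sum s_a\zeta_a$. Cohomology with supports in the diagonal is computed by the \v Cech--de Rham complex of the sequence $(s_a)$. Denote its odd \v Cech variables by $\vartheta_a$, so that the \v Cech differential is $\sum\vartheta_a$. Then
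\[
ds_1\cdots ds_m\prod_a(\zeta_a+\vartheta_a/s_a)
\]
is a cocycle, because it is closed and is killed by $\sum s_a(\zeta_a+\vartheta_a/s_a)$. Its top \v Cech component $\prod ds_a/s_a$ is the fundamental class. So the class of the diagonal is its component of \v Cech degree zero. By the Cauchy--Binet formula this is, up to a nonzero constant,
\[
\big(\varpi+\epsilon\,\omega_{H_0}(x)\omega_{H_0}(y)\big)^m,\qquad
\varpi=\sum_{H\in\mathcal A}a_H\,\omega_H(x)\omega_H(y).
\]
Contracting $\Theta(y)\varpi^m=0$ with the Euler field in $y$ gives $m\Theta(x)\Theta(y)\varpi^{m-1}=a_{\mathcal A}\varpi^m$, where $a_{\mathcal A}=\sum_{H\in\mathcal A}a_H$. Hence the class is $(1+a_{\mathcal A}/\epsilon)\varpi^m$, a unit times $\varpi^m$.

The terms of $\varpi^m$ correspond to the trees on $\{0,\dots,m\}$. Root such a tree at $0$, and let $a^-$ be the parent of $a$. Then
\[
\prod_a\frac1{z_a-z_{a^-}}=\sum_w\frac1{(z_{w_1}-z_{w_2})\cdots(z_{w_{m-1}}-z_{w_m})z_{w_m}},
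\]
summed over the $w$ in which every label precedes its parent. This follows by induction: the sum over the positions of a leaf telescopes. The $m!$ fractions indexed by all orderings, multiplied by $dz_1\cdots dz_m$, form a basis of $O^m$, which $\fS$ permutes with a twist by $\mathrm{sgn}$. Expanding \eqref{eq:G} as a sum over trees shows that $\varpi^m$ has matrix proportional to $G$ in this basis. Now apply Lemma \ref{lem:smash}.
\end{proof}

\subsection{Wall crossing}\label{sec:wall}

For $0\ne\gamma\in Q_N$, let $\fq_\gamma\subset A$ be the prime generated by $(\bt,\gamma)$. By \eqref{eq:F}, the lattices $\M$ and $\M^\vee$ agree at all other primes of height one.

Let $s$ be rational and $\theta=\pm(\eta-s\xi)$. Write $\bt=t_1\theta+t_2\xi$ and $\fp=(t_2)$. Define reflexive lattices $\M^\theta_+\subset\M^\theta_-$ between $\M$ and $\M^\vee$ by their localisations. At $\fq_\gamma$, both equal $\M$ if $(\theta,\gamma)>0$, and both equal $\M^\vee$ if $(\theta,\gamma)<0$. At $\fp$, the lattice $\M_+^\theta$ equals $\M$ and $\M_-^\theta$ equals $\M^\vee$. These lattices are $\g$-stable, and they are free because $\dim A=2$. The dual of $\M^\theta_\pm$ is $\M^{-\theta}_\mp$.

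The quotient $M_s=\M_\fp/t_2\M_\fp$ is a Verma module over $\C((t_1))$. It has the Jantzen filtration by the images $M_s^k$ of $\M_\fp\cap t_2^k\M^\vee_\fp$. The two $\C[[t_1]]$-lattices $\M_+^{\pm\theta}/t_2\M_+^{\pm\theta}$ in $M_s$ induce lattices $G_k^{\pm\theta}$ in $M_s^k/M_s^{k+1}$.

For two lattices over a discrete valuation ring with uniformiser $t$, write $[L:L']=\sum_jv^{k_j}$ if $L'$ has a basis $x_j$ such that $L$ has the basis $t^{k_j}x_j$. Taking $\theta=\eta-s\xi$, define operators
\begin{align*}
J_s^\pm e^\mu&=\sum_{k,\gamma}v^{\pm k}\,[G^\theta_k(\mu)_\gamma:G_k^{-\theta}(\mu)_\gamma]\,e^{\mu-\gamma},\\
Je^\mu&=\sum_{k,\gamma}v^k\dim\big(M(\mu)^k/M(\mu)^{k+1}\big)_\gamma\,e^{\mu-\gamma}.
\end{align*}

\begin{prop}\label{prop:wall}
Let $s_1<\dots<s_l$ be the slopes of the nonzero elements of $Q_N$. Then $J=J^+_{s_1}$, $\ J^-_{s_i}=J^+_{s_{i+1}}$ for $i<l$, and $J^-_{s_l}=\overline J$.
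\end{prop}

We prove this with the theory of weights. For rational exponents one can use mixed Hodge modules \cite{Sa}, and for arbitrary complex exponents we use mixed twistor modules \cite{Mo}. The facts needed are the following.
\begin{enumerate}
\item Mixed perverse sheaves carry a weight filtration $W$, for which morphisms are strict. Pure objects are semisimple, and local systems of rank one are pure.
\item Projective direct images preserve purity. The extensions $j_!$ and $j_*$ across a hypersurface $y=0$ are defined on mixed objects.
\item (Gabber's theorem, see \cite[\S5.1]{BB}.) Let $\cK$ be pure of weight $w$, and put $\cK_t=\cK\otimes y^t$ over $\C[[t]]$. Then $j_!\cK_t\to j_*\cK_t$ is injective, and its cokernel is killed by a power of $t$. For $k\in\Z$, the subobject $W_{w-k}\,j_!\cK$ is the image of $j_!\cK_t\cap t^kj_*\cK_t$, and $W_{w-k}\,j_*\cK$ is the image of $j_*\cK_t\cap t^kj_!\cK_t$.
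\end{enumerate}
Statement (3) expresses that the weight filtration on nearby cycles is the monodromy filtration. As in \cite{BB}, objects over $\C[[t]]$ are limits of their truncations.

For a perverse sheaf $\cK$ on $Y\times\C^\times$, let $j^+\cK$ be its extension to $Y\times\PP^1$ by $j_!$ at $0$ and by $j_*$ at $\infty$. Let $j^-\cK$ be the opposite extension, and let $\omega^\pm\cK$ be the direct image of $j^\pm\cK$ on $Y$. This is the relative form of Deligne's fibre functor \cite{Ka}. The functor $\omega^\pm$ is exact by Artin's theorem, because it is both a $*$-image and a $!$-image under affine morphisms.

\begin{lem}\label{lem:gabber}
Let $\cK$ be pure of weight $w$. Then $W_{w-k}\,\omega^+\cK$ is the image of $\omega^+\cK_t\cap t^k\omega^-\cK_t$, and $\gr^W_{w-k}\omega^+\cK\cong\gr^W_{w+k}\omega^-\cK$ as perverse sheaves. In particular, if $Y$ is a point, then
\[
\sum_kv^k\dim\gr^W_{w-k}\omega^+\cK=[\omega^+\cK_t:\omega^-\cK_t].
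\]
\end{lem}

\begin{proof}
By (3), the first assertion holds for $j^\pm$ in place of $\omega^\pm$, and also with the signs exchanged. Multiplication by $t^{-k}$ then identifies the graded pieces. Summands of $\cK$ pulled back from $Y$ contribute nothing to $\omega^\pm\cK_t$, so we discard them. Then no composition factor of $j^\pm\cK$ is pulled back from $Y$, and each has a perverse direct image. On the Serre subcategory which they generate, the direct image is therefore exact and preserves weights.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
Fix $\mu$ and a depth $\gamma\ne0$, and keep the notation of \S\ref{sec:local}. Let $T$ be the torus with characters $y_\theta$, $\theta\in\Z\xi+\Z\eta$. Define $f:U\to T$ by $f^*y_\theta=\prod_az_a^{(\theta,\alpha_{i(a)})}$. Then $E_A=E\otimes f^*\cL$. Here $\cL=y_\theta^{t_1}y_{\theta'}^{t_2}$ whenever $\bt=t_1\theta+t_2\theta'$, up to a rescaling of $\bt$.

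Let $\cK_!$ and $\cK_*$ be the $(\chi\cdot\mathrm{sgn})$-isotypic components of ${}^pH^mf_!E$ and ${}^pH^mf_*E$. They come from a local system of rank one on the smooth affine variety $U/\fS$, so they have weights $\le m$ and $\ge m$ respectively. The image $\cK$ of $\cK_!\to\cK_*$ is thus pure of weight $m$.

For a basis $(\theta,\theta')$ of $\Z\xi+\Z\eta$, let $\Omega_{\theta,\theta'}$ be the exact functor which applies $\omega^+$ first in the variable $y_{\theta'}$ and then in $y_\theta$. It depends on $\theta'$ only modulo $\theta$. Put $\Lambda_{\theta,\theta'}=\Omega_{\theta,\theta'}(\cK\otimes\cL)$. This is a free $A$-module with special fibre $\Omega_{\theta,\theta'}\cK$. Over $K$ there is no difference between $j_!$ and $j_*$, so all these modules are lattices in one space. Likewise $\Lambda_{\theta,\theta'}$ and $\Lambda_{\theta,-\theta'}$ agree after inverting $t_2$.

\smallskip\noindent{\em Step 1.} We show that for generic $\epsilon$,
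\begin{equation}\label{eq:ends}
\Lambda_{\xi,\pm\eta}=\M_\gamma,\qquad\Lambda_{-\xi,\pm\eta}=\M^\vee_\gamma .
\end{equation}
In $\PP^m$, blow up the flats of the arrangement formed by $\mathcal A$ and the hyperplane at infinity. Then blow up strata of the boundary until $y_\xi$ and $y_\eta$ become morphisms to $\PP^1$. The closure of $H_0$ is transversal to all the centres, so we obtain a normal crossing compactification of $U$.

If some $z_a$ has a pole along a boundary component, then so does $1-\sum z_a$. We may therefore choose $\epsilon$ so that $E$ has nontrivial monodromy around every such component. Across these components $j_!=j_*$. They include all components on which $y_\xi$ has a pole, and all those on which $y_\eta$ has a zero or pole while $y_\xi$ does not vanish. Hence, on isotypic components,
\[
\Omega_{\xi,\pm\eta}(\cK_!\otimes\cL)=H^m_c(U,E_A),\qquad
\Omega_{-\xi,\pm\eta}(\cK_*\otimes\cL)=H^m(U,E_A).
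\]
By exactness, $\Lambda_{\xi,\pm\eta}$ is a quotient of the first module, and $\Lambda_{-\xi,\pm\eta}$ is a saturated submodule of the second. Lemma \ref{lem:dict} gives \eqref{eq:ends}.

\smallskip\noindent{\em Step 2.} The sheaf $\cK$ is smooth outside a curve in $T$, which has finitely many branches at infinity. Choose vectors $\theta_0=\xi,\theta_1,\dots,\theta_d=-\xi$, in order along the half circle through $\eta$, such that consecutive ones form bases. We require that they include the directions of all $\eta-s_i\xi$, and that on each branch some $y_{\theta_i}$ has order zero.

In the compactification $\PP^1\times\PP^1$ given by $(y_{\theta_i},y_{\theta_{i+1}})$, the curve then avoids $(0,\infty)$ and $(\infty,0)$. Near these points $\cK$ is an iterated extension of external products, so the extensions in the two variables commute there. At $(0,0)$ and $(\infty,\infty)$ they commute because they are of the same kind. Therefore
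\begin{equation}\label{eq:commute}
\Omega_{\theta_i,\theta_{i+1}}\cK\cong\Omega_{\theta_{i+1},\theta_i}\cK
\end{equation}
as mixed objects, and $\Lambda_{\theta_i,\theta_{i+1}}=\Lambda_{\theta_{i+1},\theta_i}$. The same holds for the vectors $-\theta_i$.

So, as we rotate from $\xi$ to $-\xi$ on either side, the lattice changes only on passing some $\pm\theta_i$, and only at the prime which vanishes on the line $\C\theta_i$. By \eqref{eq:ends}, it must change there from $\M_\gamma$ to $\M_\gamma^\vee$. Hence, for $0<i<d$,
\begin{equation}\label{eq:ident}
\Lambda_{\pm\theta_i,\theta_{i-1}}=(\M_+^{\pm\theta_i})_\gamma,\qquad
\Lambda_{\theta_i,\theta_{i+1}}=(\M_-^{\theta_i})_\gamma .
\end{equation}

\smallskip\noindent{\em Step 3.} Let $\theta=\theta_i$ be proportional to $\eta-s\xi$. Write $\omega_1^\pm$ and $\omega_2^\pm$ for the functors in the variables $y_{\theta_i}$ and $y_{\theta_{i-1}}$. Put $\cK_k=\gr^W_{m-k}\omega_2^+\cK$. The functors $\mathcal F\mapsto\omega_1^\pm\mathcal F_{t_1}$ are exact, take values in free $\C[[t_1]]$-modules, and agree after inverting $t_1$.

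By \eqref{eq:ident}, they send the weight filtration of $\omega_2^+\cK$ to saturated filtrations of $(\M_+^{\pm\theta}/t_2\M_+^{\pm\theta})_\gamma$. By Lemma \ref{lem:gabber}, these become the Jantzen filtration of $M_s$ after inverting $t_1$. Hence $\omega_1^\pm(\cK_k)_{t_1}=(G_k^{\pm\theta})_\gamma$. Now apply Lemma \ref{lem:gabber} to each pure sheaf $\cK_k$, and use $\gr^W_{m+k}\omega_2^-\cK\cong\cK_k$. We get
\[
\sum_jv^j\dim\gr^W_{m-j}\,\omega_1^+\omega_2^\pm\cK
=\sum_kv^{\pm k}\,[(G_k^\theta)_\gamma:(G_k^{-\theta})_\gamma].
\]
Thus the weight polynomials of $\Omega_{\theta_i,\theta_{i-1}}\cK$ and $\Omega_{\theta_i,\theta_{i+1}}\cK$ are the matrix coefficients of $J_s^+$ and $J_s^-$. By \eqref{eq:ends}, the same computation at $\theta=\xi$ and $\theta=-\xi$ gives the coefficients of $J$ and $\overline J$. If $s$ is not a slope, then only $k=0$ occurs and $J_s^+=J_s^-$. The proposition follows from \eqref{eq:commute}.
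\end{proof}

\subsection{The lattices on a wall}\label{sec:onwall}

Fix $\theta=\pm(\eta-s\xi)$. Let $\fa$, $\fl$ and $\fa'$ be the sums of the weight spaces of $\g$ on which $\theta$ is negative, zero and positive respectively. A superscript $\pm$ denotes the intersection with $\n^\pm$. We show that $\M_\pm^\theta$ factorises in the manner of a Wakimoto module \cite{FF}, without using free fields.

If $(\theta,\gamma)=0$, the PBW theorem gives $V_\gamma=(\fa^-V)_\gamma\oplus K\U(\fl^-)_\gamma$. Let $\phi_\theta$ be the projection to the second summand. Like any Harish-Chandra projection, it is multiplicative on the part of $\U(\n^-)$ of $\theta$-degree zero. Let $B=B(\mu)$ be the space of $\fa^+$-invariants in $\bigoplus_{(\theta,\gamma)=0}V_\gamma$. It is the orthogonal complement of $\ker\phi_{-\theta}$.

Apply $\phi_\theta\otimes\phi_{-\theta}$ to \eqref{eq:F}. All terms with $(\theta,\beta_j)\neq0$ vanish. So $F^\fl=(\phi_\theta\otimes\phi_{-\theta})F$ satisfies the recursion \eqref{eq:F} for $\fl$, with the same scalars $D(\gamma)$. In our range of depths there are three cases. In each we name a basis $\{x\}$ of $\U(\fl^-)$ and integers $k(x)$.
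\begin{itemize}
\item No root has slope $s$. The basis is $\{1\}$, and $k(1)=0$.
\item Some $\beta\in\Delta_N$ has slope $s$. Then $F^\fl$ is the inverse Shapovalov form for $\Sl(2)$, $\osp(1|2)$ or $\mathfrak{gl}(1|1)$, with shifted weight $\mu+\bt$. The basis consists of the nonzero powers $f_\beta^j$ of a root vector. Put $k(f_\beta^j)=1$ if $\beta$ is singular for $\mu$ and $j\ge n_\beta(\mu)$, and $k(f_\beta^j)=0$ otherwise.
\item $s=0$. Then $\fl^-=\bigoplus_{n\geq1}\dot\h(-n)$ and $F^\fl=\exp\sum_nI_n/D(n\delta)$, where $I_n=\sum_{\beta_j=n\delta}f^j\otimes\tau(e^j)$. Since $\mu$ is critical, $D(n\delta)=nt_2\hgt\delta$. The basis consists of monomials, and $k(x)$ is the degree of $x$.
\end{itemize}
In every case $F^\fl$ is nondegenerate, and the dual lattice of $A\U(\fl^-)$ which it defines has the basis $t_2^{-k(x)}x$. In particular $\phi_\theta:B\to K\U(\fl^-)$ is bijective. Let $b_x\in B$ correspond to $x$, and put
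\[
B_+=\bigoplus_xA\,b_x,\qquad B_-=\bigoplus_xA\,t_2^{-k(x)}b_x .
\]

\begin{lem}\label{lem:abc}
Let $L$ be the localisation of $\M_\pm^\theta$ at a prime $\fq$ of height one.
\begin{enumerate}
\item[(a)] If $(\theta,\gamma)>0$, then $L_\gamma=(\fa^-L)_\gamma$.
\item[(b)] If $(\theta,\gamma)<0$, then $L_\gamma=\{y\in V_\gamma\mid\fa^+y\subset L\}$.
\item[(c)] If $(\theta,\gamma)=0$, then $L_\gamma=(\fa^-L)_\gamma\oplus(A_\fq B_\pm)_\gamma$.
\item[(d)] In $\theta$-degree zero, $\phi_\theta$ is injective on the $\fa^+$-invariants of $M_s$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient $L/\M_\fq$ is filtered by highest weight modules over the residue field, generated in depths $\gamma'\neq0$ with $D(\gamma')\in\fq$. By the definition of $L$ we have $(\theta,\gamma')\le0$, with strict inequality if $\fq\neq\fp$. By the PBW theorem, the $\fa^-$-coinvariants of a highest weight module generated in depth $\gamma'$ lie in depths with $(\theta,\gamma)\le(\theta,\gamma')$. This proves (a). Statement (b) is the dual of (a) for $-\theta$.

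Let $\fq\neq\fp$ and $(\theta,\gamma)=0$. The same argument gives $L_\gamma=(\fa^-L)_\gamma\oplus A_\fq\U(\fl^-)_\gamma$, and similarly for the dual lattice and $-\theta$. Hence $\phi_\theta(L\cap B)$ is the dual lattice of $A_\fq\U(\fl^-)$ defined by $F^\fl$. This is $A_\fq\U(\fl^-)$, so (c) holds.

For (d), we may take the vector to be a polynomial in $t_1$ with coefficients in $\U(\n^-)$. The action of $e^j$ has degree at most one in $t_1$, and the linear term has symbol $(\theta,\beta_j)\,\partial/\partial f^j$ on the symmetric algebra $S(\n^-)$. So the symbol of the leading coefficient of an $\fa^+$-invariant vector does not involve $\fa'^-$. Having $\theta$-degree zero, it lies in $S(\fl^-)$, and is not killed by $\phi_\theta$.

Finally let $\fq=\fp$. By (d) and a count of dimensions, the map $y\mapsto(e^jy)_{e^j\in\fa^+}$ on $(\M_\fp)_\gamma$ keeps its rank modulo $\fp$, and $\phi_\theta$ maps its kernel isomorphically onto $A_\fp\U(\fl^-)_\gamma$. This gives (c) for the sign $+$. Now dualise these statements for $-\theta$. They say that $(\fa^-\M_\fp^\vee)_\gamma$ is saturated, with complement $(B\cap\M^\vee_\fp)_\gamma=(A_\fp B_-)_\gamma$. This is (c) for the sign $-$.
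\end{proof}

\begin{lem}\label{lem:extend}
Every homogeneous $K$-linear map $z:B(\mu')\to B(\mu)$ extends uniquely to a homogeneous $\U(\fa)$-linear map $V(\mu')\to V(\mu)$. For any signs $\iota',\iota$, if $z$ maps $B_{\iota'}$ into $B_\iota$, then the extension maps $\M^\theta_{\iota'}$ into $\M^\theta_\iota$. A homogeneous $\U(\fa)$-linear map $M_s(\mu')\to M_s(\mu)$ of $\theta$-degree zero is determined by its values on the reductions of the $b_x$.
\end{lem}

\begin{proof}
We use induction on the height of the depth $\gamma$. The module $V$ is free over $\U(\fa^-)$, and by duality it is cofree over $\U(\fa^+)$.

If $(\theta,\gamma)\geq0$, then $V_\gamma=(\fa^-V)_\gamma\oplus B_\gamma$. Put $z(fy)=fz(y)$ for $f\in\fa^-$; this is well defined by freeness. If $(\theta,\gamma)<0$, cofreeness and the absence of $\fa^+$-invariants give a unique $z(y)$ with $ez(y)=z(ey)$ for all $e\in\fa^+$.

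For $e\in\fa^+$ and $f\in\fa^-$, with $fy$ of depth $\gamma$, the induction hypothesis gives
\[
efz(y)=([e,f]\pm fe)z(y)=z(efy).
\]
In the first case this shows that $z$ commutes with $\fa^+$. In the second it shows that $z(fy)-fz(y)$ is $\fa^+$-invariant, hence zero. Uniqueness and the remaining assertions follow by the same induction from Lemma \ref{lem:abc}(a)--(c).
\end{proof}

Let $z_x$ be the extension of the map which sends $b_1$ to $b_x$ and the other basis vectors to zero. Put $\mathbf W(\mu)=z_1\M_+^\theta(\mu)$. Applying Lemma \ref{lem:extend} to the matrix units of $B$ gives
\begin{equation}\label{eq:factor}
\M_+^\theta=\bigoplus_xz_x\mathbf W,\qquad\M_-^\theta=\bigoplus_xt_2^{-k(x)}z_x\mathbf W,\qquad
G_k^\theta=\bigoplus_{k(x)=k}z_x(\mathbf W/t_2\mathbf W).
\end{equation}
The map $b_1\mapsto b_1$ extends to an isomorphism $\mathbf W(\mu')\cong\mathbf W(\mu)$.

Let $u\in M_s(\mu)$ be a singular vector of depth $\gamma$ such that $\phi_\theta(u)=x_0$ is a basis element. Right multiplication by $u$ is a homomorphism $M_s(\mu-\gamma)\to M_s(\mu)$. It sends $b_x$ to $b_{xx_0}$, by Lemma \ref{lem:abc}(d) and the multiplicativity of $\phi_\theta$. By Lemma \ref{lem:extend},
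\begin{equation}\label{eq:right}
\big(z_x\mathbf W(\mu-\gamma)\big)\,u\equiv z_{xx_0}\mathbf W(\mu)\pmod{t_2}.
\end{equation}

\subsection{The imaginary wall}\label{sec:imag}

Now let $s=0$ and $\theta=\eta$, and write $t=t_1$. Let $Z$ be the space of singular vectors of $M_0(\mu)$. Their depths are multiples of $\delta$. Since $(\delta,\alpha_i)=0$ for all $i$, the space $Z$ is a subalgebra of $\C((t))\otimes\U(\n^-)$. Let $Z_+$ be its augmentation ideal.

Each chamber $C$ defines a projection $\phi_C$ in depths $n\delta$, as in \S\ref{sec:onwall}. Let $\phi_C^1$ be its linear part, with values in $\dot\h(-n)$, which we identify with $\dot\h$. It kills any product of two elements whose depths are positive multiples of $\delta$.

The first assertion of the next lemma is due to Gorelik \cite{Go}. The operators $R_{n,\alpha}$ are linearised versions of the reflections of Miura opers (cf.\ \cite{HMVY}).

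\begin{lem}\label{lem:imag}
The maps $\phi_{\pm\eta}:Z\to\C((t))\otimes S(\fl^-)$ are isomorphisms of algebras. On the part of $Z_+/Z_+^2$ of depth $n\delta$, we have $\phi^1_{-\eta}=R_n\circ\phi^1_\eta$.
\end{lem}

\begin{proof}
Iterating \eqref{eq:F} expresses $F_\gamma$ as a sum over sequences of positive roots with sum $\gamma$. The denominators are the values of $D$ on the partial sums, and only multiples of $\delta$ give poles at $\fp$. For a linear form $p$ on $\dot\h(-n)$, put
\[
u_p=D(n\delta)\,(1\otimes p\phi^1_{-C})F_{n\delta}.
\]
Sequences with a proper partial sum in $\Z\delta$ contribute zero, so $u_p$ is regular at $\fp$. We also have
\[
e_iu_p=D(n\delta)\,(1\otimes p\phi^1_{-C}f_i)F_{n\delta-\alpha_i},
\]
and for the same reason this vanishes modulo $\fp$. Thus $u_p$ defines an element of $Z$.

As in \S\ref{sec:onwall}, $D(n\delta)(\phi_C^1\otimes\phi_{-C}^1)F_{n\delta}=I_n$. Hence $\phi_C^1(u_p)=(1\otimes p)I_n$, which runs through $\dot\h(-n)$. So $\phi_C$ is surjective on $Z$. With Lemma \ref{lem:abc}(d) this proves the first assertion, and shows that every $\phi_C^1$ is bijective on $Z_+/Z_+^2$.

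Let $C'$ be adjacent to $C$ across the wall of an indivisible root $\alpha$ which is positive on $C$. Both $\phi_C$ and $\phi_{C'}$ factor through the projection to the enveloping algebra of the subalgebra of $\n^-$ whose roots lie in $\Z\alpha+\Z\delta$. In that subalgebra, the real root vectors and the $\alpha(-j)$ span an ideal. Hence $\phi^1_C\equiv\phi^1_{C'}$ modulo $\alpha(-n)$, and likewise for $-C$ and $-C'$. Using this in each tensor factor in turn, we see that
\[
D(n\delta)(\phi^1_{C'}\otimes\phi^1_{-C})F_{n\delta}-I_n
\]
is a multiple of $\alpha(-n)\otimes\alpha(-n)$. Since $\tau(\alpha(n))$ is proportional to $\alpha(-n)$, evaluation on the $u_p$ gives
\begin{equation}\label{eq:rankone}
\phi^1_{C'}(\phi^1_C)^{-1}:\ h\mapsto h+c\,(h,\alpha)\,\alpha
\end{equation}
for some $c\in\C((t))$.

To find $c$, let $\sum x_a\otimes x^a$ be the Casimir tensor of $\dot\g$. At the critical level, the Sugawara vector
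\[
\frac12\sum_{0<j<n}\sum_ax_a(-j)x^a(j-n)+\sum_ax_a(-n)x^a(0),
\]
applied to the highest weight vector, lies in $Z$. Let $\dot\rho$ and $\rho_C$ be the Weyl vectors of $\dot\g$ for the fixed Borel subalgebra and for $C$. Let $\dot\mu$ be the projection of $\mu+t\eta$ to $\dot\h$. Under $\phi_C^1$ the first sum gives $(n-1)\rho_C$. In the second sum, the Cartan terms give $\dot\mu-\dot\rho$ and the root terms give $\dot\rho+\rho_C$. The total is $\dot\mu+n\rho_C$.

So \eqref{eq:rankone} sends $\dot\mu+n\rho_C$ to $\dot\mu+n\rho_{C'}$. Since $\rho_{C'}=\rho_C-\varepsilon_\alpha\alpha$ and $2(\rho_C,\alpha)=(\alpha,\alpha)$, the map \eqref{eq:rankone} is $R_{n,\alpha}$. Composing along the gallery completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix a slope $s$ and put $\theta=\eta-s\xi$. Define the unitriangular operator
\[
H_se^\mu=\sum_\gamma\,[G_0^\theta(\mu)_\gamma:G_0^{-\theta}(\mu)_\gamma]\,e^{\mu-\gamma}.
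\]
If no root has slope $s$, then $J_s^\pm=H_s$ by \eqref{eq:factor}.

Let $s=0$. By \eqref{eq:factor}, \eqref{eq:right} and Lemma \ref{lem:imag}, multiplication identifies the $k$-th layer of $M_0(\mu)$ with the tensor product of the top layer and $Z_+^k/Z_+^{k+1}=S^k(Z_+/Z_+^2)$. It identifies $G_k^{\pm\eta}$ with $G_0^{\pm\eta}\otimes S^k(\Gamma_\pm)$, where $\Gamma_\pm$ is the inverse image of $\fl^-[[t]]$ under $\phi^1_{\pm\eta}$. In depth $n\delta$ we have $[\Gamma_+:\Gamma_-]=\sum_jv^{k_{n,j}(\mu)}$. Hence $J_0^\pm=H_0T_\delta^\pm$.

Let $s$ be the slope of $\beta\in\Delta_N$, and let $\beta$ be singular for $\mu$. By \eqref{eq:factor}, $M_s^2=0$, and $M_s^1$ begins with a line of depth $n_\beta(\mu)\beta$. This line consists of singular vectors. Let $u_\pm$ be the vectors on it with $\phi_{\pm\theta}(u_\pm)=f_\beta^{n_\beta(\mu)}$. By \eqref{eq:right},
\[
G_1^{\pm\theta}(\mu)=G_0^{\pm\theta}(\beta{\downarrow}\mu)\,u_\pm .
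\]
Let $c'_\beta(\mu)$ be the order of $u_+/u_-$ in $t_1$. Put $Y_\beta e^\mu=v^{c'_\beta(\mu)}e^{\beta\downarrow\mu}$, and $Y_\beta e^\mu=0$ when $\beta$ is not singular for $\mu$. Then $J_s^\pm=H_s(1+v^{\pm1}Y_\beta)$.

Proposition \ref{prop:wall} now gives $\overline J=J\Psi'$, where $\Psi'$ is defined like $\Psi$ with $c'_\beta$ in place of $c_\beta$. We have $J=\mathbf LP$, where $\mathbf L$ is the invertible matrix of weight multiplicities of the irreducible modules. Since $\mathbf L$ does not depend on $v$, it follows that $\overline P=P\Psi'$. It remains to show that $c'_\beta=c_\beta$.

Put $v=\exp\hbar$. From $\Psi'=P^{-1}\overline P$ we get $\overline{\Psi'}=\Psi'^{-1}$, so $\log\Psi'$ is odd in $\hbar$. The logarithm of the factor of $\Psi'$ attached to a real root $\beta$ is
\[
-2\hbar\,Y_\beta(1+Y_\beta)^{-1}+O(\hbar^3)=-2\hbar X_\beta-2\hbar^2X'_\beta+O(\hbar^3).
\]
Here $X'_\beta$ lowers weights by multiples of $\beta$, and its coefficient from $e^\mu$ to $e^{\beta\downarrow\mu}$ is $c'_\beta(\mu)$. The factor attached to $\delta$ has an expansion of the same form. Its term $X_\delta$ is multiplication by a fixed series in $e^{-\delta}$, and so commutes with every $X_\beta$. By the Campbell--Hausdorff formula, the vanishing of the coefficient of $\hbar^2$ in $\log\Psi'$ reads
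\[
X'_\delta+\sum_{\beta\in\Delta_N}X'_\beta=\sum_{\beta'\prec\beta''}[X_{\beta'},X_{\beta''}].
\]
Taking the coefficient from $e^\mu$ to $e^{\beta\downarrow\mu}$ gives $c'_\beta(\mu)=c_\beta(\mu)$. Thus $\overline P=P\Psi$, which is \eqref{eq:KL}. The character formula follows by inverting $\ch M(\nu)=\sum_\mu p_{\mu\nu}(1)\ch L(\mu)$. \qed

\begin{proof}[Proof of Corollary \ref{cor:twisted}]
By Lemma \ref{lem:dict}, for $\g$ and $\g'$ alike, $\dim L(\lambda)_\gamma$ is the rank of $H_c^m\to H^m$ for a local system of rank one on $U/\fS$, whenever $\kappa\neq0$ is small. Put $q=\exp(\pi\sqrt{-1}\kappa)$ and keep $\epsilon$ fixed. The monodromy is $q^{2(\alpha_i,\alpha_j)}$ where points of different colours $i,j$ meet, and $q^{-2(\lambda-\rho,\alpha_i)}$ where a point of colour $i$ meets $0$. Around the discriminant of colour $i$ it is $q^{(\alpha_i,\alpha_i)}$ if $\alpha_i$ is odd, and $-q^{(\alpha_i,\alpha_i)}$ if $\alpha_i$ is even.

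These local systems are defined over $\C[q^{\pm1}]$, so the rank is the same for all but finitely many $q\in\C^\times$. The substitution $q\mapsto-q$ exchanges the families attached to $\g$ and $\g'$. The two characters are therefore equal.
\end{proof}

We end with a comment on the remaining twisted types. The closed formula \eqref{eq:R} rests on the Sugawara vector of depth $n\delta$, which for a twisted algebra exists only when $n$ is divisible by the order of the twist. We expect that the other depths can be handled by a computation in the affine subalgebras of rank one, but we have not carried this out.

\end{document}
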